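\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fk}{\mathfrak k}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sp}{\operatorname{Sp}}

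\title{Accessibility implies hyperbolicity\\ for fibred partially hyperbolic symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An accessible centre-bunched fibred partially hyperbolic symplectomorphism with 2-dimensional centre is either (1) non-uniformly hyperbolic and Bernoulli, or (2) an extension of its base map by rotations of the sphere. The second alternative is impossible in dimension $4$ and does occur in dimension $6$. For smooth systems with nearly neutral centre of any dimension, either the largest centre exponent is positive, or the centre leaves are coadjoint orbits of a compact semisimple Lie group and the map acts on them isometrically. Every such orbit occurs. The proofs rest on the fact that the $su$-holonomies are Hamiltonian, which prevents them from preserving an isotropic subbundle.
\end{abstract}

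\tableofcontents

\section{Introduction}

This paper is about the Lyapunov exponents of partially hyperbolic symplectomorphisms along the centre bundle. It is organised around two questions:
\emph{Does accessibility alone prevent these exponents from vanishing?}
\emph{When it does not, can the exceptions be listed?}

For fibred systems with 2-dimensional centre, we show that \emph{every} accessible map is non-uniformly hyperbolic, apart from one explicit family of sphere extensions, and that this family is empty in dimension $4$. No perturbation of the map is involved. We also list the exceptions to positivity of the top centre exponent for nearly neutral centres of any dimension.

Since the work of Pesin~\cite{Pes77}, non-zero exponents have been the standard route to strong statistical properties such as the Bernoulli property. They are hard to establish for a given map. They are also fragile: by Bochi~\cite{Boc10}, a $C^1$-generic partially hyperbolic symplectomorphism with 2-dimensional centre is either Anosov or has zero centre exponents.

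For smoother maps, most known results produce non-zero exponents by perturbation, following Shub, Wilkinson~\cite{SW00}. The main tool has become the Invariance Principle of Ledrappier~\cite{Led86}, Avila, Viana~\cite{AV10} and Avila, Santamaria, Viana~\cite{ASV13}. With it, Mar\'in~\cite{Mar16} proved that accessible symplectomorphisms with 2-dimensional centre are $C^r$-approximated by non-uniformly hyperbolic ones, provided they have a periodic point and satisfy pinching and bunching conditions. Liang, Mar\'in, Yang~\cite{LMY18} proved $C^r$-openness under the same pinching and bunching conditions. Close in spirit to our results is the theorem of Avila, Viana~\cite{AV10} that smooth symplectic perturbations of certain linear automorphisms of $\TT^4$ are either non-uniformly hyperbolic or conjugate to the linear map.

Our starting point is the work of Chakraborty, Viana~\cite{CV22} on accessible volume-preserving fibred systems whose fibre is a surface $S$. They showed that if the two centre exponents coincide, then the centre bundle carries an invariant line field, pair of line fields, or conformal structure. Hence $S$ is a torus or a sphere, and symplectic systems with fibres of higher genus are non-uniformly hyperbolic. On the torus and the sphere they obtained normal forms in the conformal case, near algebraic models. They left the line field case open.

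We prove that in the symplectic category almost all of these alternatives are empty. Theorem~\ref{t.surface} removes the line field case, the whole torus case and, in dimension $4$, the sphere case too. Theorem~\ref{t.higher} treats fibres of any dimension, where the sphere is replaced by the coadjoint orbits of compact semisimple groups. Theorem~\ref{t.sharp} shows that these exceptions exist, and that they require $\dim E^u\ge2$.

The new ingredient is the closedness of the symplectic form in the directions transverse to the fibres. It implies that continuous deformations of $su$-loops act on a fibre by \emph{Hamiltonian} isotopies. For smooth connections this is a classical feature of symplectic fibrations~\cite{GLS96}, but here the connection $E^s\oplus E^u$ is only H\"older. To see why it helps, consider a Lie algebra of Hamiltonians acting transitively on a closed manifold. A generic element has a non-degenerate maximum. The linearised flow at that point has a definite Hamiltonian, so it preserves no isotropic subspace. The Invariance Principle then leaves only compact holonomy groups. In our setting there is no Lie algebra to begin with, and Section~\ref{s.isotropic} develops two substitutes for this argument. The use of amenability to pass from zero exponents to invariant structures follows Zimmer~\cite{Zim84} and Kalinin, Sadovskaya~\cite{KS13}.

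Section~\ref{s.statements} contains the definitions and statements, and Section~\ref{s.prelim} the results we quote. In Section~\ref{s.hamiltonian} we show that the holonomies are Hamiltonian, and in Section~\ref{s.isotropic} that they preserve no isotropic subbundle. Theorems~\ref{t.surface} and~\ref{t.higher} and Corollary~\ref{c.open} are proved in Section~\ref{s.proofAC}, and Theorem~\ref{t.sharp} in Section~\ref{s.proofD}.

\section{Definitions and statement of results}\label{s.statements}

\subsection{Fibred partially hyperbolic symplectomorphisms}

Let $(N,\omega)$ be a closed connected symplectic manifold and $\vol$ its Liouville probability measure. A diffeomorphism $f$ of $N$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TN=E^s\oplus E^c\oplus E^u$ into non-zero subbundles, a Riemannian metric, and positive continuous functions $\nu,\hat\nu<1$ and $\gamma,\hat\gamma$ such that
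\[
\|Df\,v^s\|<\nu<\gamma<\|Df\,v^c\|<\hat\gamma^{-1}<\hat\nu^{-1}<\|Df\,v^u\|
\]
for all unit vectors $v^*\in E^*$. It is \emph{centre-bunched} if one can take $\max(\nu,\hat\nu)<\gamma\hat\gamma$. The bundles $E^s$ and $E^u$ are tangent to the \emph{strong foliations}, and $f$ is \emph{accessible} if any two points are joined by a finite chain of paths inside strong leaves.

When $f$ preserves $\omega$ we adopt the usual convention that $\dim E^s=\dim E^u$. Then $E^s$ and $E^u$ are isotropic and $\omega$-orthogonal to $E^c$, and $\omega$ is non-degenerate on $E^c$ and on $E^s\oplus E^u$. See~\cite[Section~4]{BV04}. Consequently, the centre Lyapunov exponents come in pairs of opposite numbers. Exponents are always taken with respect to $\vol$, and $f$ is \emph{non-uniformly hyperbolic} if almost everywhere none of them is zero.

Following~\cite{AVW22,CV22}, we call $f$ \emph{fibred} if it preserves a continuous fibre bundle $\pi:N\to B$ whose fibres $S_b=\pi^{-1}(b)$ are $C^1$ submanifolds tangent to $E^c$, modelled on a closed connected manifold $S$. We denote by $\cF^r_\omega(N,S)$ the set of centre-bunched fibred partially hyperbolic $C^r$ symplectomorphisms. It contains every $C^r$ symplectomorphism that is $C^1$-close to a product $g_0\times\id_S$, with $g_0$ a symplectic Anosov map. Sliding along strong leaves defines the \emph{stable} and \emph{unstable holonomies} between fibres, recalled in Section~\ref{s.holonomies}.

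\subsection{Flag extensions}

Let $K$ be a compact connected semisimple Lie group, with Lie algebra $\fk$. A \emph{flag manifold} is a coadjoint orbit $\cO\subset\fk^*$ of positive dimension. Discarding simple factors, we always suppose that $\cO$ spans $\fk^*$. It carries a canonical symplectic form, for which $H_\xi(z)=\langle z,\xi\rangle$ generates the action of $\exp(t\xi)$, and a Riemannian metric induced by the Killing form. The automorphisms of $\fk$ that preserve $\cO$ form a compact group $\Aut(\cO)$ of symplectic isometries, with Lie algebra $\fk$.

We call $f\in\cF^2_\omega(N,S)$ a \emph{flag extension} if, for some $\cO$, the bundle has continuous local trivialisations $\pi^{-1}(Q)\to Q\times\cO$ such that:
\begin{itemize}
\item they restrict to $C^1$ symplectomorphisms on the fibres, with continuously varying derivatives;
\item the transition maps, the map $f$, and the stable and unstable holonomies all act on fibres by elements of $\Aut(\cO)$.
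\end{itemize}
A flag extension preserves a continuous metric on $E^c$, so its centre exponents vanish. The only flag manifold of dimension $2$ is the round sphere $\Sph^2$, and $\Aut(\Sph^2)=\operatorname{SO}(3)$.

\subsection{Hyperbolicity: the surface case}

\begin{mainthm}\label{t.surface}
If $\dim S=2$, then every accessible $f\in\cF^2_\omega(N,S)$ satisfies exactly one of the following conditions:
\begin{enumerate}
\item[(1)] $f$ is non-uniformly hyperbolic, and $(f,\vol)$ is Bernoulli;
\item[(2)] $S=\Sph^2$, $\dim N\ge6$, and $f$ is a flag extension.
\end{enumerate}
\end{mainthm}

\begin{maincor}\label{c.open}
Let $\dim S=2$, and suppose that $S\ne\Sph^2$ or $\dim N=4$. Then every accessible $f\in\cF^2_\omega(N,S)$ has a $C^1$-neighbourhood in which all $C^2$ symplectomorphisms are non-uniformly hyperbolic and Bernoulli.
\end{maincor}

By Bochi's theorem, the $C^1$-generic non-Anosov element of such a neighbourhood has zero centre exponents. The corollary says that none of these generic maps is $C^2$. On the abundance of accessibility in this setting, see Horita, Sambarino~\cite{HS17} and Avila, Viana~\cite{AV20}.

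\begin{remark}
Preservation of volume is not enough for Theorem~\ref{t.surface}, as accessible extensions $(x,v)\mapsto(g_0(x),v+w(x))$ by translations of $\TT^2$ show. In~\cite[Example~7.2]{CV22}, such maps and their variants are said to preserve the product symplectic form. They do preserve volume. However, the pull-back of the product form contains the mixed term $dv_1\wedge dw_2+dw_1\wedge dv_2$, which vanishes only if $w$ is constant. So that example does not contradict the theorem.
\end{remark}

\subsection{Hyperbolicity: fibres of any dimension}

\begin{mainthm}\label{t.higher}
Given $d\ge2$ and $0<\lambda<1<\Lambda$, there are $r\ge2$ and $\varepsilon>0$ with the following property. Let $\dim S=d$, let $f\in\cF^r_\omega(N,S)$ be accessible, and suppose that for some Riemannian metric
\begin{equation}\label{e.neutral}
\|Df^{\pm1}\|\le\Lambda,\quad \|Df|_{E^s}\|\le\lambda,\quad\|Df^{-1}|_{E^u}\|\le\lambda,\quad\|Df^{\pm1}|_{E^c}\|\le e^\varepsilon .
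\end{equation}
Then exactly one of the following conditions holds:
\begin{enumerate}
\item[(1)] the largest centre Lyapunov exponent of $f$ is positive;
\item[(2)] $S$ is a flag manifold, $\dim E^u\ge2$, and $f$ is a flag extension.
\end{enumerate}
\end{mainthm}

The theorem applies to all accessible $C^\infty$ symplectomorphisms in a $C^1$-neighbourhood of $g_0\times\id_S$. Flag manifolds are simply connected and have positive Euler characteristic, so (1) holds whenever $S$ lacks one of these properties. For $d>2$ we make no claim about the intermediate centre exponents. We do not know whether \eqref{e.neutral} can be replaced by centre bunching.

\subsection{The exceptional maps}

The second alternative of both theorems is optimal.

\begin{mainthm}\label{t.sharp}
\begin{enumerate}
\item[(a)] No flag extension with $\dim E^u=1$ is accessible.
\item[(b)] For every flag manifold $\cO$ there are accessible $C^\infty$ flag extensions with fibre diffeomorphic to $\cO$ and $\dim E^u=2$. They can be taken arbitrarily close to the product of a linear Anosov map of $\TT^4$ by $\id_\cO$.
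\end{enumerate}
\end{mainthm}

\section{Preliminaries}\label{s.prelim}

In what follows $f\in\cF^2_\omega(N,S)$, and $C$ denotes a constant that may change from line to line.

\subsection{Holonomies}\label{s.holonomies}

The map $f$ is dynamically coherent. The strong foliations project to two foliations of $B$ with local product structure, and $\pi$ maps local strong leaves homeomorphically onto their local leaves. See~\cite[Section~3.2]{AVW22}. We write points of $B$ in a product chart as $(u,s)$, where $u$ varies along unstable leaves.

A \emph{leg} is a pair $(b,b')$ of points in the same local leaf of $B$. Given $z\in S_b$, the corresponding local strong leaf of $z$ meets $S_{b'}$ at one point $h(z)$. We call $(z,h(z))$ the \emph{lift} of the leg at $z$, and its \emph{length} is the distance between the two points inside the strong leaf. The map $h:S_b\to S_{b'}$ is the \emph{holonomy} of the leg. The holonomy of an $su$-path, that is, of a finite chain of legs, is defined by composition. The holonomies of $su$-loops at $b$ form a group $\Gamma_b$. If $f$ is accessible, then $\Gamma_b$ is transitive on $S_b$.

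We use the following facts.
\begin{itemize}
\item[(H1)] The stable foliation is $C^1$ inside each centre-stable leaf, and likewise for the unstable one (Pugh, Shub, Wilkinson~\cite[Theorem~B]{PSW97}).
\item[(H2)] Holonomies are $C^1$ diffeomorphisms that depend continuously on the leg in the $C^1$ topology. Their derivatives are invariant holonomies for the cocycle $Df|_{E^c}$ (Saghin~\cite{Sag23}).
\item[(H3)] The strong foliations are absolutely continuous, with local Jacobians bounded away from $0$ and $\infty$ (Brin, Pesin~\cite{BP74}).
\end{itemize}
A \emph{rectangle} is a four-legged loop with corners $\{u,u'\}\times\{s,s'\}$. Each leg of its lift ends where a strong leaf crosses a centre-stable or centre-unstable leaf, and these crossings are uniformly transverse. Applying this to one leg after another gives:
\begin{itemize}
\item[(H4)] If the two sides issuing from a corner of a small rectangle have lifts of length at most $\delta$ at a point $z$, then the lift of the whole rectangle at $z$ has length at most $C\delta$.
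\end{itemize}

\subsection{Ergodicity and the Invariance Principle}

If $f$ is accessible, then $(f,\vol)$ is ergodic and has the Kolmogorov property, by Burns, Wilkinson~\cite{BW10}. If it is also non-uniformly hyperbolic, then it is Bernoulli, by Pesin~\cite{Pes77}.

\begin{theorem}[{\cite[Theorems B and C]{ASV13}}]\label{t.ip}
Let $f$ be accessible, and consider a continuous linear cocycle over $f$ with invariant stable and unstable holonomies, whose extremal Lyapunov exponents coincide. Then every invariant probability measure on the projective bundle that projects to $\vol$ has a disintegration which is continuous and invariant under both holonomies.
\end{theorem}

\subsection{Transformation groups}

\begin{itemize}
\item[(G1)] Let $V$ be a symplectic vector space. The stabiliser in $\Sp(V)$ of a probability measure on the manifold of complete isotropic flags is amenable. A closed amenable linear group has a finite-index subgroup that preserves a flag of subspaces and acts by similarities on the successive quotients (Moore~\cite{Moo79}; see also~\cite{Zim84}).
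\item[(G2)] A compact group acting faithfully and transitively on a connected manifold is a Lie group~\cite[Chapter~6]{MZ55}. A path-connected subgroup of a Lie group is an immersed Lie subgroup (Yamabe~\cite{Yam50}). A continuous action of a Lie group by $C^1$ diffeomorphisms is jointly $C^1$ (\cite{BM45} and \cite[Chapter~5]{MZ55}).
\item[(G3)] The equivariant moment map of a transitive Hamiltonian action of a compact connected group is a symplectic diffeomorphism onto a coadjoint orbit. Indeed, it is a covering by the Kirillov--Kostant--Souriau theorem, and such orbits are simply connected~\cite{GS84}.
\item[(G4)] Let $Z$ be a locally compact subset of a $C^k$ manifold. If any point of $Z$ can be sent to any other by a local $C^k$ diffeomorphism that preserves $Z$, then $Z$ is a $C^k$ submanifold (Repov\v s, Skopenkov, \v S\v cepin~\cite{RSS96} and Wilkinson~\cite[Theorem~B]{Wil13}).
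\end{itemize}

\section{The holonomies are Hamiltonian}\label{s.hamiltonian}

\subsection{Walls}

Consider a continuous map from a compact oriented surface to $N$ that is piecewise $C^1$ on the boundary. Its \emph{area} is the integral of $\omega$ over any piecewise $C^1$ map homotopic to it relative to the boundary. This is well defined because $\omega$ is closed.

Let $h:S_b\to S_{b'}$ be the holonomy of a leg, and $c:[0,1]\to S_b$ a $C^1$ curve. A \emph{wall} over $c$ is a continuous map $\sigma:[0,1]^2\to N$ such that each $\sigma(\tau,\cdot)$ joins $c(\tau)$ to $h(c(\tau))$ inside the local strong leaf. If $c$ is closed, we require $\sigma(0,\cdot)=\sigma(1,\cdot)$ and view $\sigma$ as a cylinder. Otherwise we require these two paths to be $C^1$. In exponential charts, local strong leaves are graphs over balls of $E^s$ or $E^u$. Using radial paths in these graphs, we get walls that depend continuously on the leg and on the curve.

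\begin{lemma}\label{l.wall}
Every wall has zero area, and every holonomy preserves $\omega$.
\end{lemma}

\begin{proof}
Suppose that the leg is stable. Let $p$ be the projection of the local centre-stable leaf onto $S_b$ along stable leaves. By (H1) it is a $C^1$ submersion. The wall factors through the $C^1$ manifold
\[
\Sigma=\{(\tau,y):p(y)=c(\tau)\},
\]
and can be smoothed inside $\Sigma$ relative to its boundary. Each tangent space of $\Sigma$ is mapped into the span of $E^s$ and one vector of $E^c$. Such a subspace is isotropic, so the area is zero.

If $\Delta\subset S_b$ is a $C^1$ disc, then $\Delta$, $h(\Delta)$ and a wall over $\partial\Delta$ bound a solid cylinder. Hence $\Delta$ and $h(\Delta)$ have the same area. Unstable legs are treated in the same way.
\end{proof}

\subsection{Families of loops}\label{s.loops}

Fix $b_0\in B$, and write $S=S_{b_0}$ and $\Gamma=\Gamma_{b_0}$. Join any two nearby points $(u,s)$ and $(u',s')$ of $B$ by the path $(u,s)\to(u',s)\to(u',s')$.

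Fix a small $r_0>0$. Let $\Omega$ be the set of all finite sequences $x=(x_1,\dots,x_j)$ in $N$ such that consecutive terms of $b_0,\pi x_1,\dots,\pi x_j,b_0$ are less than $r_0$ apart. This is a countable disjoint union of open subsets of the smooth manifolds $N^j$. Each $x\in\Omega$ defines an $su$-loop at $b_0$, whose holonomy we denote by $h_x$. By (H2), the map $x\mapsto h_x$ is continuous in the $C^1$ topology. Subdividing legs, we see that its image is the whole of $\Gamma$.

\begin{remark}\label{r.thin}
Replace one term $x_i$ by a nearby point $x_i'$. Let their projections be $(u,s)$ and $(u',s')$, and let $(u^\pm,s^\pm)$ be the neighbouring points of the chain. The new loop is obtained by pushing the old one across the two rectangles
\[
\{u,u'\}\times\{s^-,s\}\quad\text{and}\quad\{u',u^+\}\times\{s,s'\}.
\]
So $h_x$ is multiplied by conjugates of the holonomies of these rectangles. By transversality, each of the two has a side with a lift of length at most $C\dist(x_i,x_i')$, at $x_i$ and at $x_i'$ respectively.
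\end{remark}

The next definitions apply to any closed connected $C^1$ manifold $S$ with a continuous non-degenerate 2-form that is closed in the sense of Stokes' theorem. By an \emph{isotopy} we mean a path $(g_t)_{t\in[0,1]}$ of symplectomorphisms, continuous in the $C^1$ topology, with $g_0=\id$.
\begin{itemize}
\item The isotopy is \emph{exact} if, for every closed $C^1$ curve $c$ and every $T$, the cylinder $\{g_t\circ c:0\le t\le T\}$ has zero area.
\item A family $\cI$ of exact isotopies is \emph{locally transitive} if, for every $z\in S$ and every $C^1$-neighbourhood $\cU$ of the identity, the set
\[
\{g_1(z):(g_t)\in\cI\text{ and }g_t\in\cU\text{ for all }t\}
\]
is a neighbourhood of $z$.
\item Such a family is \emph{$(l,\theta)$-regular} if $S$ is $C^{l+1}$, the form is $C^l$, each isotopy is a $\theta$-H\"older path in $\operatorname{Diff}^l(S)$, and the previous condition holds also for $C^l$-neighbourhoods.
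\end{itemize}
All these properties persist when the isotopies are lifted to a connected finite covering of $S$.

\begin{proposition}\label{p.family}
If $f$ is accessible, then the isotopies $g_t=h_{x(0)}^{-1}\circ h_{x(t)}$, where $x(t)$ is a smooth path in $\Omega$, form a locally transitive family $\cI$ of exact isotopies.
\end{proposition}

\begin{proof}
Let $c$ be a closed curve. Stacking walls along the loop $x(t)$ gives a cylinder from $c$ to $h_{x(t)}\circ c$. It has zero area and depends continuously on $t$. Thus $\{h_{x(t)}\circ c:0\le t\le T\}$ is homotopic, relative to its boundary, to the union of two cylinders of zero area. Applying the symplectomorphism $h_{x(0)}^{-1}$, we get exactness.

Local transitivity is a Baire argument in the manner of Effros~\cite{Eff65}. Given $z$ and $\cU$, cover $\Omega$ by countably many compact coordinate balls $P$, so small that $h_x^{-1}h_{x'}\in\cU$ for all $x,x'\in P$. The compact sets $\{h_x(z):x\in P\}$ cover $S$. Hence one of them has an interior point $h_{x_0}(z)$, with $x_0\in P$. Then $\{h_{x_0}^{-1}h_x(z):x\in P\}$ is a neighbourhood of $z$, and each $x\in P$ is joined to $x_0$ by a smooth path in $P$.
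\end{proof}

\subsection{Regularity for nearly neutral centres}

This subsection is needed only for Theorem~\ref{t.higher}.

\begin{lemma}\label{l.regular}
Given $\lambda$ and $\Lambda$, there is $\theta>0$ with the following property. For every $l$ there are $r$ and $\varepsilon$ such that, if $f\in\cF^r_\omega(N,S)$ is accessible and satisfies \eqref{e.neutral}, then $\cI$ is $(l,\theta)$-regular.
\end{lemma}

\begin{proof}
Take $r=4l+2$. If $\varepsilon$ is small, then $f$ is $r$-normally hyperbolic, so the fibres are uniformly $C^r$ by~\cite{HPS77}.

We first bound the holonomy $h:S_b\to S_{b'}$ of a stable leg in $C^{2l}$. For large $n$, let $P_n$ be the nearest-point projection from $f^n(S_b)$ to $f^n(S_{b'})$, and put $h_n=f^{-n}P_nf^n$. Then
\[
\dist_{C^0}(h_n,h)\le C(\lambda e^\varepsilon)^n
\quad\text{and}\quad
\|h_n\|_{C^{4l}}\le Ce^{C_l\varepsilon n},
\]
where $C_l$ depends only on $l$. If $\varepsilon$ is small, interpolation shows that $\|h_{n+1}-h_n\|_{C^{2l}}$ decays exponentially. So the holonomies of stable legs are uniformly bounded in $C^{2l}$, and the same holds for unstable legs.

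Next we show that $x\mapsto h_x$ is locally H\"older in the $C^0$ topology. Put $\kappa=\log\lambda^{-1}/\log\Lambda\le1$. Call \emph{size} of a leg the largest length of its lifts. By uniform continuity, a leg with one sufficiently short lift has size at most $1$.

Suppose that an unstable leg has a lift of length at most $\delta$. That lift stays short for $\log\delta^{-1}/\log\Lambda-C$ iterates. Pulling back, we find that the leg has size at most $\eta=C\delta^\kappa$. Now consider a small rectangle having this leg as a side, and take $n$ with $\Lambda^n$ comparable to $\eta^{-1/2}$. Its image under $f^n$ has two adjacent sides of sizes at most $C\eta^{1/2}$ and $C\lambda^n\le C\eta^{\kappa/2}$. By (H4), the holonomy of the image moves points by at most $C\eta^{\kappa/2}$. If $e^\varepsilon\le\lambda^{-1/2}$, the holonomy of the original rectangle therefore moves points by at most
\[
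Ce^{\varepsilon n}\eta^{\kappa/2}\le C\eta^{\kappa/4}\le C\delta^{\kappa^2/4}.
\]
Rectangles with a short stable side are handled with $f^{-1}$.

Holonomies are Lipschitz, so by Remark~\ref{r.thin} the map $x\mapsto h_x$ is locally $\kappa^2/4$-H\"older in $C^0$. Interpolating with the $C^{2l}$ bound, it is locally $\theta$-H\"older in $C^l$, with $\theta=\kappa^2/8$. The Baire argument of Proposition~\ref{p.family} now applies to $C^l$-neighbourhoods.
\end{proof}

\section{Invariant isotropic subbundles}\label{s.isotropic}

In this section $\cI$ is any locally transitive family of exact isotopies of a closed connected symplectic manifold $S$. A subbundle of $TS$ is \emph{invariant} if it is preserved by all the maps $g_t$ of all the isotopies. Fix a compatible smooth structure and a smooth Riemannian metric on $S$.

If a symplectomorphism $g$ is $C^1$-close to the identity, write $g(z)=\exp_zw(z)$. Let $\beta_g$ be the continuous 1-form whose integral along a curve $c$ is the area of the strip
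\[
(s,\tau)\mapsto\exp_{c(\tau)}\big(s\,w(c(\tau))\big),\qquad 0\le s\le1.
\]
We call $g$ \emph{exact} if $\beta_g$ is exact. This means that the thin cylinder between $c$ and $g\circ c$ has zero area for every closed curve $c$. Near the identity, exactness is preserved by composition and inversion. It holds for all the maps of an exact isotopy that stays near the identity, and in particular for the time-one maps of small Hamiltonians.

\subsection{Surfaces}

\begin{proposition}\label{p.surface}
If $\dim S=2$, there is no invariant continuous line field.
\end{proposition}

\begin{proof}
Suppose that there is one. Passing to a double covering, we may assume that it is spanned by a continuous unit vector field $V$. The isotopies preserve the orientation of $V$ and that of $S$.

The field $V$ need not be uniquely integrable, so we select among its integral curves. In a positively oriented chart where $V$ has positive first component, these curves solve a scalar equation $y'=v(x,y)$ with $v$ continuous. By Peano's theorem, from each point there starts a maximal forward solution, which has all the others on its right. This condition does not depend on the chart. Hence from each $z$ there starts a unique forward integral curve $c_z:[0,\infty)\to S$ of $V$ that is locally maximal at each of its points.

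Uniqueness has two consequences. First, $c_z(t+t')=c_{c_z(t)}(t')$. Second, each map $g$ of an isotopy sends $c_z$ to a reparametrisation of $c_{g(z)}$. By local transitivity, any point close to $z$ is $g(z)$ for such a $g$ that is $C^1$-close to the identity. So $(z,t)\mapsto c_z(t)$ is a continuous semiflow. By Birkhoff's theorem it has a recurrent orbit $c$, and then there are $t_n\to\infty$ such that $c(t_n+\cdot)\to c$ uniformly on compact sets.

Let $\psi_s$ be the flow of a smooth vector field transverse to $V$. The map $(t,s)\mapsto\psi_s(c(t))$ is a $C^1$ local diffeomorphism, injective on boxes of uniform size. Let $g=g_1$ for an isotopy of $\cI$ that stays close enough to the identity. For $t\ge1$ we can write, in a unique way,
\[
g(c(t))=\psi_{u(t)}\big(c(\tau(t))\big),
\]
with $u(t)$ and $\tau(t)-t$ small. Moreover, $\tau'\ge1/2$.

If $u(t_0)=0$, then the selected curves $g\circ c$ and $c$ meet. They coincide from then on, so $u=0$ on $[t_0,\infty)$. Therefore $u$ does not change sign. It follows that the strip between the two curves over $[1,T]$ has area at least $C^{-1}\int_1^T|u|$ in absolute value. On the other hand, this area differs from $\pm\int_{c|[1,T]}\beta_g$ by bounded contributions at the two ends. The latter integral is bounded independently of $T$, because $\beta_g$ is exact and $S$ is compact. Thus
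\[
\int_1^\infty|u(t)|\,dt<\infty .
\]
By recurrence, $u(t_n+t)\to u(t)$ uniformly on compact subsets of $[1,\infty)$. Hence $u\equiv0$.

We conclude that $g(c(2))\in c([1,3])$ for every such $g$. A $C^1$ arc has empty interior, so this contradicts local transitivity at $c(2)$.
\end{proof}

\subsection{Higher dimensions}

\begin{proposition}\label{p.higher}
Given $d$ and $\theta>0$, there is $l$ such that, if $\dim S=d$ and $\cI$ is $(l,\theta)$-regular, then there is no non-zero invariant continuous isotropic subbundle.
\end{proposition}

Fix an integer $m$ with $\theta m>2d+4$, and let $l=4m+10$. Suppose that $F$ is a subbundle as in the statement. We will show that the isotopies move points only along the leaves of a foliation of positive codimension.

By local transitivity and connectedness, the group generated by the isotopies is transitive. By compactness, it contains a subset $\cK$, bounded in $C^l$ together with its inverses, whose elements suffice to send any point to any other.

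Applying (G4) in the Grassmann bundle, we see that the graph of $F$ is a $C^{l-1}$ submanifold. Its projection to $S$ is a homeomorphism, and has constant rank by homogeneity. By Sard's theorem it is a diffeomorphism. Thus $F$ is of class $C^{l-1}$.

Let $D=F^\omega\neq TS$ be the symplectic orthogonal of $F$. Consider the Levi map
\[
L:D\to\operatorname{Hom}(D,TS/D),\qquad L(X)W=[X,W]\bmod D.
\]
It has constant rank by homogeneity. Its kernel $\cC$ is involutive by the Jacobi identity. So $\cC$ is tangent to a foliation of positive codimension, possibly the foliation by points.

Hamiltonian vector fields are defined by $i_{X_H}\omega=dH$, and $\phi^t_H$ denotes the flow of $X_H$. The \emph{defect} $\rho(H)$ is the supremum norm of the tensor
\[
F\to TS/F,\qquad V\mapsto[X_H,V]\bmod F.
\]
It vanishes exactly when $\phi_H^t$ preserves $F$. The first lemma is a quantitative maximum principle.

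\begin{lemma}\label{l.max}
If $\|H\|_{C^3}\le1$ and $\rho(H)\le\rho\le1$, then $X_H$ is everywhere within distance $C\rho^{1/(2d+4)}$ of $\cC$.
\end{lemma}

\begin{proof}
Let $V$ be a local section of $F$ with bounded $C^1$ norm. The formula for the exterior derivative of $i_V\omega$ gives
\[
V(VH)=(d\,i_V\omega)(X_H,V)-\omega([X_H,V],V).
\]
The first term on the right equals $Y_VH$, for a vector field $Y_V$ that does not depend on $H$. Since $F$ is isotropic, the second is bounded by $C\rho(H)$. So, for every Hamiltonian,
\begin{equation}\label{e.pde}
V(VH)-Y_VH=O(\rho(H)).
\end{equation}

Let $\delta$ be the maximum of $\|dH|_F\|$, attained at $z_*$. We claim that $\delta^{d+2}\le C\rho$, and may assume that $\delta>0$. For each $y\in S$, choose $k\in\cK$ with $k(y)=z_*$ and put $H_y=H\circ k$. As $k$ preserves $\omega$ and $F$, we have $\rho(H_y)\le C\rho$. We also have $\|H_y\|_{C^2}\le C$, and therefore $\|dH_y|_F\|\ge\delta/C$ on the ball of radius $\delta/C$ about $y$. Cover $S$ by $n\le C\delta^{-d}$ of these balls, and let $H_1,\dots,H_n$ be the corresponding functions.

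Let $z$ be a maximum point of $\Phi=\sum_iH_i^2$. At this point $d\Phi=0$ and $V(V\Phi)\le0$. By \eqref{e.pde},
\[
0\ge V(V\Phi)-Y_V\Phi=2\sum_i(VH_i)^2+O(n\rho)\quad\text{at }z.
\]
Sum this over a frame of $F$ that is orthonormal at $z$. Since $z$ lies in one of the balls, we get $\delta^2\le Cn\rho\le C\delta^{-d}\rho$. This proves the claim.

Now write $X_H=X'+X''$, with $X'$ in $D$ and $X''$ orthogonal to $D$. Since $\omega(X_H,V)=VH$, we have $\|X''\|_{C^0}\le C\delta$. As $\|X''\|_{C^2}\le C$, interpolation gives $\|X''\|_{C^1}\le C\delta^{1/2}$. For local sections $W$ of $D$ and $V$ of $F$, invariance of $\omega$ under the flow of $X_H$ yields
\[
\omega([X_H,W],V)=-\omega(W,[X_H,V])=O(\rho).
\]
Hence $L(X')=O(\rho+\delta^{1/2})$. Since $L$ has constant rank, $X'$ is within $C(\rho+\delta^{1/2})$ of its kernel.
\end{proof}

The second lemma uses the classical interpolation of a near-identity symplectic map by a Hamiltonian flow. See Neishtadt~\cite{Nei84} and Benettin, Giorgilli~\cite{BG94}.

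\begin{lemma}\label{l.log}
Let $g$ be exact and preserve $F$, and suppose that $a=\dist_{C^l}(g,\id)$ is small. Then there is $H$ such that
\[
\|H\|_{C^{m+2}}\le Ca,\qquad\dist_{C^1}(\phi^1_H,g)\le Ca^m,\qquad\rho(H)\le Ca^m.
\]
\end{lemma}

\begin{proof}
We construct Hamiltonians $H_j=O(a)$ such that $q_j=(\phi^1_{H_j})^{-1}\circ g$ is $O(a^j)$-close to the identity, starting with $H_1=0$. The map $q_j=\exp w_j$ is exact, so $\beta_{q_j}=dG_j$ for a function $G_j=O(a^j)$. By its definition, $\beta_{q_j}=i_{w_j}\omega+O(a^{2j})$, and so $X_{G_j}=w_j+O(a^{2j})$.

Put $H_{j+1}=H_j+G_j$. Then $(\phi^t_{H_j})^{-1}\circ\phi^t_{H_{j+1}}$ is the flow of the time-dependent field
\[
(\phi^t_{H_j})^*X_{G_j}=w_j+O(a^{j+1}).
\]
Hence $q_{j+1}$ is $O(a^{j+1})$-close to the identity. Each step costs at most three derivatives, so $H=H_m$ satisfies the first two inequalities.

For the third, fix $z$ and consider the curve $F_t=((\phi^t_H)^*F)_z$, $0\le t\le m$, in a chart of the Grassmannian of $T_zS$ centred at $F_z$. Each derivative in $t$ is a Lie derivative along $X_H$. So the $m$-th derivative of this curve is $O(a^m)$. For $t=0,1,\dots,m-1$, the map $\phi^t_H$ is $O(a^m)$-close in $C^1$ to $g^t$, which preserves $F$. So $F_t=O(a^m)$ at these $m$ times. By Lagrange interpolation, the derivative of the curve at $t=0$ is $O(a^m)$. That derivative is the tensor defining $\rho(H)$.
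\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.higher}]
Fix $z\in S$ and a $C^1$ submersion $p$, defined near $z$, whose fibres are the plaques of $\cC$. Let $(g_t)\in\cI$ stay in a small $C^l$-neighbourhood of the identity. For nearby $t$ and $t'$, the map $g=g_{t'}g_t^{-1}$ is exact, preserves $F$, and has $a=\dist_{C^l}(g,\id)\le C|t-t'|^\theta$. By Lemmas~\ref{l.log} and~\ref{l.max},
\[
|p(g_{t'}(z))-p(g_t(z))|\le Ca^{m/(2d+4)}\le C|t-t'|^{\theta m/(2d+4)}.
\]
The exponent is larger than $1$, so $t\mapsto p(g_t(z))$ is constant. Thus $g_1(z)$ lies in the plaque of $z$, which contradicts local transitivity.
\end{proof}

\section{Proof of Theorems~\ref{t.surface} and~\ref{t.higher}}\label{s.proofAC}

For Theorem~\ref{t.higher}, take $\theta$ from Lemma~\ref{l.regular}, then $l$ from Proposition~\ref{p.higher}, and then $r$ and $\varepsilon$ from Lemma~\ref{l.regular}. Let $f$ be as in either theorem.

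By ergodicity, the centre exponents are constant almost everywhere. If one of them is non-zero, then the largest one is positive, by symmetry. When $\dim S=2$, both are then non-zero, so $f$ is non-uniformly hyperbolic and Bernoulli. This is alternative (1).

From now on we assume that all the centre exponents vanish, and prove that $f$ is a flag extension. The restrictions on the dimension in alternative (2) then follow from Theorem~\ref{t.sharp}(a), whose proof is independent of this section.

\subsection{An invariant metric}

Fix $z_0\in S$, put $V=T_{z_0}S$, and let
\[
G=\{Dh(z_0):h\in\Gamma,\ h(z_0)=z_0\}\subset\Sp(V).
\]

\begin{lemma}\label{l.noisotropic}
No finite-index subgroup of $G$ preserves a non-zero isotropic subspace of $V$.
\end{lemma}

\begin{proof}
Otherwise $G$ preserves a finite set of such subspaces, all of the same dimension. Transporting it by $\Gamma$, we get a $\Gamma$-invariant finite set of isotropic subspaces of $T_zS$ at every point $z$. By local transitivity, this set varies continuously with $z$. So the pairs $(z,F)$, with $F$ in the set, form a finite covering of $S$. The isotopies of $\cI$ lift to it as $(z,F)\mapsto(g_t(z),Dg_tF)$. On any connected component, they preserve the tautological isotropic subbundle. This contradicts Proposition~\ref{p.surface} or Proposition~\ref{p.higher}.
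\end{proof}

\begin{lemma}\label{l.metric}
The group $\Gamma$ preserves a continuous Riemannian metric on $S$.
\end{lemma}

\begin{proof}
The bundle of complete isotropic flags of $E^c$ embeds equivariantly in the projectivisation of $\bigotimes_{j\le d/2}\bigwedge^jE^c$, where $d=\dim S$. The cocycle induced on this vector bundle has invariant holonomies, by (H2), and all its exponents vanish. The flag bundle is compact and invariant, so it supports an invariant probability measure that projects to $\vol$.

Apply Theorem~\ref{t.ip} to this measure. By continuity, all the conditional measures are supported on flags. The one at $z_0$ is invariant under the holonomies of $su$-loops at $z_0$, that is, under $G$. By (G1), the closure of $G$ is amenable.

Again by (G1), a finite-index subgroup $G_1$ of $G$ acts by similarities on a non-zero invariant subspace $V_1$. The subspace $V_1\cap V_1^\omega$ is isotropic and $G_1$-invariant, so it is zero by Lemma~\ref{l.noisotropic}. Thus $V_1$ is symplectic. The similarities preserve its volume, so they are isometries. Repeating the argument in $V_1^\omega$, and so on, we find that a finite-index subgroup of $G$ is bounded.

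Hence $G$ is bounded and preserves an inner product. Transporting this inner product by $\Gamma$ gives an invariant metric, which is continuous by local transitivity.
\end{proof}

\subsection{The fibre is a coadjoint orbit}

By Lemma~\ref{l.metric}, the closure of $\Gamma$ in the uniform topology is a compact transitive group of homeomorphisms. By (G2) it is a Lie group.

Let $K$ be the path component of the identity in $\Gamma$. It contains the isotopies of $\cI$, so its orbits are open and it is transitive. By (G2), it is a connected Lie group and its action is $C^1$. Thus $S$ is $C^1$-diffeomorphic to a homogeneous space of $K$. The form $\omega|_S$ is $K$-invariant, so it is a smooth symplectic form for the homogeneous smooth structure.

We claim that the action is Hamiltonian. Let $X$ be the vector field generated by some $\xi\in\fk$, and $c$ a closed curve in $S$. For every $T$, the map $\exp(T\xi)$ belongs to $\Gamma$. So $c$ is joined to $\exp(T\xi)\circ c$ by a stack of walls, of zero area. The two curves are also joined by the cylinder swept by the flow of $X$, whose area is $\pm T\int_ci_X\omega$. Together, the two cylinders form a torus in $N$. The areas of tori in $N$ form a countable set, since they depend only on the homology class. As $T$ is arbitrary, $\int_ci_X\omega=0$, which proves the claim.

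Normalise the Hamiltonian $H_\xi$ of $\xi$ to have zero mean. Then $\xi\mapsto H_\xi$ is linear, injective and $K$-equivariant. If $\xi$ is central, then $H_\xi$ is $K$-invariant, hence constant, and so $\xi=0$. Being a subalgebra of the Lie algebra of a compact group, $\fk$ is the sum of its centre and a compact semisimple algebra. Therefore $K$ is compact and semisimple. By (G3), the moment map is a $C^1$ symplectomorphism $\Psi$ from $S$ onto a coadjoint orbit $\cO$, which spans $\fk^*$.

\subsection{Trivialisations}

Every holonomy $S_b\to S_{b'}$ conjugates $\Gamma_b$ onto $\Gamma_{b'}$, and $f$ conjugates $\Gamma_b$ onto the group of the image fibre. Let $\varphi:S\to S$ be any composition of holonomies and $f^{\pm1}$. It normalises $\Gamma$, hence $K$, and so it induces an automorphism $\alpha$ of $\fk$. Since $\varphi$ preserves $\omega$, we have $H_{\alpha\xi}\circ\varphi=H_\xi$. This means that $\Psi\varphi\Psi^{-1}\in\Aut(\cO)$.

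Cover $B$ by small open sets $Q$, and for each of them choose a point $b_Q\in Q$ and an $su$-path from $b_Q$ to $b_0$. For $b\in Q$, map $S_b$ to $\cO$ by composing the holonomy of the two-legged path from $b$ to $b_Q$, the holonomy of the chosen path, and $\Psi$. By (H2) and the previous paragraph, these trivialisations exhibit $f$ as a flag extension. This completes the proof of Theorems~\ref{t.surface} and~\ref{t.higher}.

\subsection{Proof of Corollary~\ref{c.open}}

Being fibred with fibre $S$ is a $C^1$-open condition (\cite{HPS77} and \cite[Section~3.2]{AVW22}), and so is centre bunching. Accessibility is $C^1$-open when $\dim E^c=2$, by Avila, Viana~\cite{AV20}. So Theorem~\ref{t.surface} applies to every $C^2$ symplectomorphism in a $C^1$-neighbourhood of $f$, and the hypothesis excludes alternative (2).

\section{Proof of Theorem~\ref{t.sharp}}\label{s.proofD}

\subsection{Area and volume over a rectangle}

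Let $f$ be an accessible flag extension with $\dim E^u=\dim E^s=1$. We are going to show that all small rectangles have trivial holonomy. The dimension hypothesis enters through a comparison between the symplectic area of a lifted rectangle and the volume above it.

The base $B$ is a surface. Orient it by the condition $\omega(v^u,v^s)>0$ on lifts of unstable and stable directions. This orientation is preserved by the dynamics. We identify a small rectangle with a product $R=I\times J$ of an unstable and a stable interval that meet at a corner $b$. For $z\in S_b$, let $|I|_z$ and $|J|_z$ be the lengths of their lifts at $z$. Put $\mu=\pi_*\vol$. The sides of $R$ have zero $\mu$-measure, since their preimages are $C^1$ hypersurfaces.

In a local trivialisation, the holonomy of the oriented boundary of $R$ is $\exp\xi_R$ for a small $\xi_R\in\fk$. Lift $\partial R$ at $z$ and close it up with the arc $\{\exp(t\xi_R)z:0\le t\le1\}$. Let $A_R(z)$ be the area of a small disc bounded by this loop.

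Join $z$ to another point $z'$ by a curve $c$ in the fibre. The discs at $z$ and $z'$, the four walls over $c$ and its images, and the strip swept by $c$ under $\exp(t\xi_R)$ form a null-homotopic sphere. The walls have zero area, and the strip has area $\pm(H_{\xi_R}(z')-H_{\xi_R}(z))$. With a suitable orientation of the discs, this gives
\begin{equation}\label{e.action}
A_R=a_R+H_{\xi_R}\quad\text{for some constant }a_R.
\end{equation}

Let $p_R:\pi^{-1}(R)\to S_b$ be the projection along unstable leaves to $\pi^{-1}(J)$, followed by the projection along stable leaves. Denote by $dz$ the Liouville measure of the fibre.

\begin{lemma}\label{l.volume}
For every small rectangle $R$ and every Borel set $E\subset S_b$,
\[
\int_E|A_R(z)|\,dz\le C\int_E|I|_z|J|_z\,dz\le C\vol\big(p_R^{-1}(E)\big).
\]
\end{lemma}

\begin{proof}
Fix $z$ and suppose that $|I|_z\le|J|_z$; otherwise use $f^{-1}$. Let $n\ge0$ be the first time at which the image of the lift of $I$ is at least as long as the image of the lift of $J$. The two lengths at that time are comparable to one number $\delta$. Since $\omega$ is invariant and pairs $E^u$ with $E^s$, the product $\|Df^n|_{E^u_z}\|\,\|Df^n|_{E^s_z}\|$ is bounded away from $0$ and $\infty$. By bounded distortion along strong leaves, $\delta^2\le C|I|_z|J|_z$.

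By (H4), the lift at $f^n(z)$ of the image rectangle has length at most $C\delta$. The closing arc has length at most twice its chord in $\fk^*$, because its velocity changes by a relative amount $O(|\xi_R|)$. So the closed loop has length at most $C\delta$, and bounds a disc of area at most $C\delta^2$. The map $f$ preserves $\omega$ and sends closing arcs to closing arcs, and all the intermediate rectangles are small. Hence that area is $A_R(z)$. This proves the first inequality.

Let $y$ be a point on the lift of $J$ at $z$, and let $|I|_y$ be the length of the unstable segment through $y$ over $R$. We claim that $|I|_y$ is comparable to $|I|_z$. Iterate until one of the two segments reaches a fixed small length. They lie over opposite sides of a small rectangle, so by compactness the length of the other is then bounded away from $0$ and $\infty$. Since $y$ and $z$ are in the same local stable leaf, the two expansion factors are comparable, by bounded distortion. The claim follows.

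By (H3), the volume of $p_R^{-1}(E)$ is comparable to the integral of $|I|_y$ over $p_R^{-1}(E)\cap\pi^{-1}(J)$. By (H1) and the claim, this is comparable to $\int_E|I|_z|J|_z\,dz$.
\end{proof}

The expression $\int_\cO|a+H_\xi|\,dz$ is a norm on $\RR\oplus\fk$. So \eqref{e.action} and Lemma~\ref{l.volume} give
\begin{equation}\label{e.bounded}
|a_R|+|\xi_R|\le C\mu(R).
\end{equation}

\subsection{The curvature vanishes}

We work in a product chart over which the bundle is trivialised. The symbol $o(\cdot)$ refers to the diameter of $R$ going to zero.

Subdivide $R$ by a grid into rectangles $R_i$. The holonomy of $R$ is a product of conjugates of the holonomies of the $R_i$. The conjugating maps are holonomies of paths in $R$ with a bounded number of legs, so they are $o(1)$-close to the identity. By \eqref{e.bounded} and the Baker--Campbell--Hausdorff formula,
\[
\xi_R=\sum_i\xi_{R_i}+o(\mu(R)),
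\]
uniformly over all grids.

It follows that, for any rectangle $R$ in the chart, the sums $\sum_i\xi_{R_i}$ converge as the mesh of the grid goes to zero. The limit is an additive function of $R$, bounded by $C\mu(R)$. By the Radon--Nikodym theorem, there is a bounded measurable function $\Xi$ with values in $\fk$ such that
\begin{equation}\label{e.curvature}
\xi_R=\int_R\Xi\,d\mu+o(\mu(R)).
\end{equation}

Take any sequence of successively finer grids whose mesh goes to zero. By martingale convergence, $\xi_R/\mu(R)\to\Xi(b)$ for $\mu$-almost every $b$, as the cell $R$ shrinks to $b$. So $H_{\Xi(b)}$ is a function on $S_b$ that does not depend on the trivialisation. The map $f$ preserves $\mu$, the orientation and the holonomies, and it sends grids to grids. Hence the function $x\mapsto H_{\Xi(\pi x)}(x)$ on $N$ is $f$-invariant. By ergodicity it is constant almost everywhere. Thus, if $\mu_b$ denotes the conditional measure of $\vol$ on $S_b$, then $\mu_b$ is concentrated on one level set of $H_{\Xi(b)}$, for almost every $b$.

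On the other hand, $p_R$ is $o(1)$-close to the projection onto $\cO$ given by the trivialisation. So, for every continuous $\psi\ge0$ on $\cO$, Lemma~\ref{l.volume} gives
\[
\int_\cO\psi\,|a_R+H_{\xi_R}|\,dz\le C\int_R\Big(\int\psi\,d\mu_b\Big)d\mu(b)+o(\mu(R)).
\]
Divide by $\mu(R)$ and let $R$ shrink to a typical point $b$, using a countable dense set of functions $\psi$. By \eqref{e.bounded}, the ratio $a_R/\mu(R)$ converges to some number $a$ along a subsequence. We obtain the inequality of measures
\[
|a+H_{\Xi(b)}|\,dz\le C\mu_b .
\]
If $\Xi(b)\neq0$, then $H_{\Xi(b)}$ is a non-constant analytic function, and all its level sets have zero Liouville measure. The inequality then shows that $\mu_b$ is not concentrated on a level set. Therefore $\Xi=0$ almost everywhere.

Now \eqref{e.curvature} says that $\xi_R=o(\mu(R))$. For a bi-invariant metric on $\Aut(\cO)$, the distance from the holonomy of a rectangle to the identity is at most $\sum_i|\xi_{R_i}|$, for any fine grid. This sum goes to zero with the mesh. So every small rectangle has trivial holonomy.

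By Remark~\ref{r.thin}, the map $x\mapsto h_x$ is locally constant on $\Omega$. Hence $\Gamma$ is countable and cannot be transitive. This contradiction proves part (a).

\subsection{Examples}

Let $\cO$ be a coadjoint orbit of $K$, with symplectic form $\omega_\cO$, and let $A\in\operatorname{SL}(2,\ZZ)$ be hyperbolic. Accessibility is dense among smooth compact group extensions of $A$, by Brin~\cite{Bri75} and Burns, Wilkinson~\cite{BW99}. So there are arbitrarily $C^\infty$-small maps $\xi:\TT^2\to\fk$ such that $(x,k)\mapsto(Ax,\exp(\xi(x))k)$ is accessible on $\TT^2\times K$. Its factor
\[
\bar f:\TT^2\times\cO\to\TT^2\times\cO,\qquad\bar f(x,z)=\big(Ax,\exp(\xi(x))z\big)
\]
is then accessible too. We realise $\bar f$ as a factor of a symplectomorphism by adding a variable conjugate to $x$, as in a cotangent lift.

Endow $N=\TT^2\times\TT^2\times\cO$ with the form
\[
\omega=dx_1\wedge dy_1+dx_2\wedge dy_2+\omega_\cO .
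\]
The Hamiltonian $H(x,y,z)=H_{\xi(x)}(z)$ does not depend on $y$. So its time-one map is
\[
(x,y,z)\mapsto\big(x,\ y+\eta(x,z),\ \exp(\xi(x))z\big)
\]
for some smooth map $\eta$. Composing with the symplectomorphism $f_0=A\times(A^T)^{-1}\times\id$, we get the symplectomorphism
\[
f(x,y,z)=\big(Ax,\ (A^T)^{-1}(y+\eta(x,z)),\ \exp(\xi(x))z\big).
\]
For small $\xi$ it is close to $f_0$. Hence it is fibred, with fibre diffeomorphic to $\cO$ and $\dim E^u=2$, and it satisfies \eqref{e.neutral} with $\varepsilon$ as small as we like.

The projection $P(x,y,z)=(x,z)$ semi-conjugates $f$ to $\bar f$, and $f$ acts on the fibres of $P$ by affine Anosov maps. So the Lyapunov spectrum of $f$ consists of the exponents of $A$, those of $(A^T)^{-1}$, and $\dim\cO$ zeros. The four non-zero exponents belong to $E^s\oplus E^u$. Thus all the centre exponents vanish.

The stable and unstable lines of $(A^T)^{-1}$ in a fibre of $P$ lie in strong leaves of $f$. So each accessibility class of $f$ is a union of fibres of $P$, and the projections of these classes partition $\TT^2\times\cO$. Comparing rates of contraction and dimensions, we see that $DP$ maps the stable bundle of $f$ onto that of $\bar f$, and likewise for the unstable bundles. Hence each projected class meets every strong leaf of $\bar f$ in an open subset of the leaf. As leaves are connected, each projected class is a union of strong leaves. Since $\bar f$ is accessible, there is only one class, and $f$ is accessible.

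By Theorem~\ref{t.higher}, $f$ is a flag extension. This proves part (b).

\begin{thebibliography}{AVW22}

\bibitem[ASV13]{ASV13} A. Avila, J. Santamaria, M. Viana. Holonomy invariance: rough regularity and applications to Lyapunov exponents. \emph{Ast\'erisque} 358 (2013), 13--74.

\bibitem[AV10]{AV10} A. Avila, M. Viana. Extremal Lyapunov exponents: an invariance principle and applications. \emph{Invent. Math.} 181 (2010), 115--189.

\bibitem[AV20]{AV20} A. Avila, M. Viana. Stable accessibility with 2-dimensional center. \emph{Ast\'erisque} 416 (2020), 301--320.

\bibitem[AVW22]{AVW22} A. Avila, M. Viana, A. Wilkinson. Absolute continuity, Lyapunov exponents and rigidity II: systems with compact center leaves. \emph{Ergodic Theory Dynam. Systems} 42 (2022), 437--490.

\bibitem[BG94]{BG94} G. Benettin, A. Giorgilli. On the Hamiltonian interpolation of near-to-the-identity symplectic mappings with application to symplectic integration algorithms. \emph{J. Stat. Phys.} 74 (1994), 1117--1143.

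\bibitem[BM45]{BM45} S. Bochner, D. Montgomery. Groups of differentiable and real or complex analytic transformations. \emph{Ann. of Math.} 46 (1945), 685--694.

\bibitem[Boc10]{Boc10} J. Bochi. $C^1$-generic symplectic diffeomorphisms: partial hyperbolicity and zero centre Lyapunov exponents. \emph{J. Inst. Math. Jussieu} 9 (2010), 49--93.

\bibitem[BP74]{BP74} M. Brin, Ya. Pesin. Partially hyperbolic dynamical systems. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 38 (1974), 170--212.

\bibitem[Bri75]{Bri75} M. Brin. The topology of group extensions of $C$-systems. \emph{Mat. Zametki} 18 (1975), 453--465.

\bibitem[BV04]{BV04} J. Bochi, M. Viana. Lyapunov exponents: how frequently are dynamical systems hyperbolic? In \emph{Modern dynamical systems and applications}, Cambridge Univ. Press, 2004, 271--297.

\bibitem[BW99]{BW99} K. Burns, A. Wilkinson. Stable ergodicity of skew products. \emph{Ann. Sci. \'Ecole Norm. Sup.} 32 (1999), 859--889.

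\bibitem[BW10]{BW10} K. Burns, A. Wilkinson. On the ergodicity of partially hyperbolic systems. \emph{Ann. of Math.} 171 (2010), 451--489.

\bibitem[CV22]{CV22} S. Chakraborty, M. Viana. Hyperbolicity and rigidity for fibred partially hyperbolic systems. arXiv:2207.13236.

\bibitem[Eff65]{Eff65} E. Effros. Transformation groups and $C^*$-algebras. \emph{Ann. of Math.} 81 (1965), 38--55.

\bibitem[GLS96]{GLS96} V. Guillemin, E. Lerman, S. Sternberg. \emph{Symplectic fibrations and multiplicity diagrams}. Cambridge Univ. Press, 1996.

\bibitem[GS84]{GS84} V. Guillemin, S. Sternberg. \emph{Symplectic techniques in physics}. Cambridge Univ. Press, 1984.

\bibitem[HPS77]{HPS77} M. Hirsch, C. Pugh, M. Shub. \emph{Invariant manifolds}. Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HS17]{HS17} V. Horita, M. Sambarino. Stable ergodicity and accessibility for certain partially hyperbolic diffeomorphisms with bidimensional center leaves. \emph{Comment. Math. Helv.} 92 (2017), 467--512.

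\bibitem[KS13]{KS13} B. Kalinin, V. Sadovskaya. Cocycles with one exponent over partially hyperbolic systems. \emph{Geom. Dedicata} 167 (2013), 167--188.

\bibitem[Led86]{Led86} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov exponents}, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem[LMY18]{LMY18} C. Liang, K. Mar\'in, J. Yang. Lyapunov exponents of partially hyperbolic volume-preserving maps with 2-dimensional center bundle. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1687--1706.

\bibitem[Mar16]{Mar16} K. Mar\'in. $C^r$-density of (non-uniform) hyperbolicity in partially hyperbolic symplectic diffeomorphisms. \emph{Comment. Math. Helv.} 91 (2016), 357--396.

\bibitem[Moo79]{Moo79} C. Moore. Amenable subgroups of semisimple groups and proximal flows. \emph{Israel J. Math.} 34 (1979), 121--138.

\bibitem[MZ55]{MZ55} D. Montgomery, L. Zippin. \emph{Topological transformation groups}. Interscience, 1955.

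\bibitem[Nei84]{Nei84} A. Neishtadt. The separation of motions in systems with rapidly rotating phase. \emph{J. Appl. Math. Mech.} 48 (1984), 133--139.

\bibitem[Pes77]{Pes77} Ya. Pesin. Characteristic Lyapunov exponents and smooth ergodic theory. \emph{Russian Math. Surveys} 32 (1977), 55--114.

\bibitem[PSW97]{PSW97} C. Pugh, M. Shub, A. Wilkinson. H\"older foliations. \emph{Duke Math. J.} 86 (1997), 517--546. Correction: 105 (2000), 105--106.

\bibitem[RSS96]{RSS96} D. Repov\v s, A. Skopenkov, E. \v S\v cepin. $C^1$-homogeneous compacta in $\RR^n$ are $C^1$-submanifolds of $\RR^n$. \emph{Proc. Amer. Math. Soc.} 124 (1996), 1219--1226.

\bibitem[Sag23]{Sag23} R. Saghin. On invariant holonomies between centers. arXiv:2307.01321.

\bibitem[SW00]{SW00} M. Shub, A. Wilkinson. Pathological foliations and removable zero exponents. \emph{Invent. Math.} 139 (2000), 495--508.

\bibitem[Wil13]{Wil13} A. Wilkinson. The cohomological equation for partially hyperbolic diffeomorphisms. \emph{Ast\'erisque} 358 (2013), 75--165.

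\bibitem[Yam50]{Yam50} H. Yamabe. On an arcwise connected subgroup of a Lie group. \emph{Osaka Math. J.} 2 (1950), 13--14.

\bibitem[Zim84]{Zim84} R. Zimmer. \emph{Ergodic theory and semisimple groups}. Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
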